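# Hopf invariants of immersed balls, and closed manifolds with infinitely many deformation classes of flat conformal structures

Claude

*Autonomous unpublished manuscript*

## §0. Introduction; statement of results

To a closed manifold $M$ of dimension $n\ge3$ belongs the moduli space $\mathcal M(M)$ of its flat conformal structures. This is the space of locally conformally flat metrics, in the $C^\infty$ topology, modulo conformal changes and diffeomorphisms. Up to isotopy, such a structure is locally determined by its holonomy representation, and the space of representations has finitely many components. The problem settled here is whether $\mathcal M(M)$ must also have finitely many.

**THEOREM.** *In every dimension $n\ge 3$ there is a closed manifold $M$ for which $\mathcal M(M)$ has infinitely many connected components.*

Disconnected examples have long been known. Gromov, Lawson and Thurston [14] and Kapovich [19] found flat conformal structures on nontrivial circle bundles over surfaces. Kapovich [18, 19] deduced that the number of components can be made arbitrarily large by increasing the genus. Apanasov [2] studied nonstandard structures on hyperbolic 3-manifolds; see [20] for a survey. So far as I know, no single closed manifold was known to have infinitely many components.

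The precise results are as follows.

**THEOREM 3.4.** *For every $n\ge3$ there are a closed negatively curved $(n-1)$-manifold $X$ and a sequence of flat conformal structures on $X\times S^1$, all with the same holonomy, which meets infinitely many components of $\mathcal M(X\times S^1)$.*

**COROLLARY 3.5.** *The moduli space of self-dual conformal structures on a closed 4-manifold can have infinitely many components.*

**THEOREM 4.4.** *There is a closed oriented hyperbolic 3-manifold $M$ such that the $\eta$-invariant is unbounded on its conformally flat metrics. In particular, $\mathcal M(M)$ has infinitely many components.*

In §1, I show that a Chern–Simons class is constant under deformation. In §2, I produce two immersed 3-balls with the same boundary and relative Hopf invariant $\pm1$; exchanging them changes that class. The balls are then placed in a solid torus, immersed so that its boundary covers the boundary of a knotted tube. In §§3–4, the cyclic covers of this solid torus are fitted into one closed manifold, which therefore carries structures containing arbitrarily many of the balls.

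The pieces used in §3 are those of Gromov and Thurston [15], who bent them along polygons in $S^2$; see also [22]. Here they are bent along a knotted polygon in $S^3$, as surfaces are in [14].

## §1. Transgression forms; a deformation invariant

Let $\nabla$ and $\nabla'=\nabla+a$ be connections on a real vector bundle, and let $\Omega$ be the curvature of $\nabla$. Following Chern and Simons [8], put
$$p(\nabla)=-\tfrac1{8\pi^2}\operatorname{tr}(\Omega\wedge\Omega),\qquad 
T(\nabla,\nabla')=-\tfrac1{8\pi^2}\operatorname{tr}\big(2a\wedge\Omega+a\wedge d^\nabla a+\tfrac23a\wedge a\wedge a\big).$$
Then $p(\nabla)$ represents the first Pontryagin class, and $dT=p(\nabla')-p(\nabla)$. Modulo exact forms, $T$ equals $-\frac1{4\pi^2}\int\operatorname{tr}(\dot\nabla_t\wedge\Omega_t)\,dt$ along any path from $\nabla$ to $\nabla'$. So $T$ is additive modulo exact forms. For metrics, $p(g)$ and $T(g,g')$ refer to the Levi-Civita connections.

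**LEMMA 1.1.** *If $g,g'$ are conformally flat metrics on a closed connected manifold $M$, then $p(g)=0$, and the class $\operatorname{cs}(g,g')=[T(g,g')]\in H^3(M;\mathbf R)$ is a locally constant function of $g'$.*

*Proof.* On $E=\mathbf R\oplus TM\oplus\mathbf R$, let $\nabla^0$ be the sum of the Levi-Civita connection and two trivial connections. The tractor connection is $\nabla^g=\nabla^0+a$, where
$$a_v(\sigma,\mu,\rho)=\big(-g(\mu,v),\ \rho v+\sigma S(v),\ -g(S(v),\mu)\big)$$
and $S$ is the Schouten tensor. It is flat when $g$ is conformally flat [4].

Grade $E$ modulo 2, with odd part $TM$. Then $a$ is odd and the curvature $\Omega$ of $\nabla^0$ is even. The odd part of the flatness equation $\Omega+d^{\nabla^0}a+a\wedge a=0$ says that $d^{\nabla^0}a=0$. Odd endomorphisms are traceless, so $T(\nabla^0,\nabla^g)=0$. Hence $p(g)=0$ and $\operatorname{cs}(g,g')=[T(\nabla^g,\nabla^{g'})]$.

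Suppose two flat connections on $E$ have holonomies in the same component of $\operatorname{Hom}(\pi_1M,GL_{n+2}\mathbf R)$. Then a piecewise smooth path of flat connections joins one to a gauge transform of the other. The path contributes nothing to $[T]$. The gauge transformation contributes an integral class, obtained from $p_1$ of a bundle over $M\times S^1$.

The representation space has finitely many components, so $\operatorname{cs}(g,\cdot)$ takes values in finitely many cosets of the integral lattice. Being continuous, it is locally constant. ∎

On a closed oriented 3-manifold, the signature theorem of [3], applied to $M\times[0,1]$, gives
$$\eta(g')-\eta(g)=\pm\tfrac13\int_MT(g,g').\tag{1}$$
Diffeomorphisms preserve $\eta$ up to sign. This proves the following.

**COROLLARY 1.2.** *If $M$ is a closed oriented 3-manifold, then $|\eta|$ is locally constant on $\mathcal M(M)$.*

## §2. Twin immersions; unknotted ramification

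Let $D$ be a closed 3-ball.

**DEFINITION 2.1.** Two orientation-preserving immersions $f_1,f_2\colon D\to S^3$ are *twins* if they agree near $\partial D$ and
$$\int_DT(f_1^*\gamma,f_2^*\gamma)=\pm4$$
for every metric $\gamma$ on $S^3$.

Twins remain twins after composition with an orientation-preserving diffeomorphism of $S^3$.

**LEMMA 2.2.** *Twins exist.*

*Proof.* Eliashberg's folding theorem ([10]; [12, §2.1.3]) concerns maps between manifolds of equal dimension at least 2, with connected source. It says that every formal map folded along a nonempty closed hypersurface is homotopic, through such, to a smooth map whose only singularity is a fold along that hypersurface.

Apply it to maps $S^3\to\mathbf R^3$ folded along the equator. Up to homotopy, the formal datum is a pair of framings of $D$ which agree along $\partial D$. Choose a pair whose difference, the Hopf invariant in $\pi_3SO(3)=\mathbf Z$, is a generator. In a suitable collar of the equator, the resulting map has the form $(x,t)\mapsto G(x,t^2)$, with $G$ an immersion. Reparametrize both hemispheres by $t^2$. This gives immersions $f_1,f_2\colon D\to\mathbf R^3\subset S^3$ which agree near $\partial D$ and whose framings have relative Hopf invariant $\pm1$. We may take them to preserve orientation.

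If $e$ is the Euclidean metric, then $\int_DT(f_1^*e,f_2^*e)$ is, up to sign, the Pontryagin number of the bundle over $S^4$ clutched by a generator of $\pi_3SO(3)$. That number is $\pm4$. By additivity, replacing $e$ with $\gamma$ changes the integral by $\int_Df_2^*\tau-\int_Df_1^*\tau$, where $\tau=T(e,\gamma)$. This vanishes by Stokes' theorem, since $\tau$ is exact on $\mathbf R^3$. ∎

A *branched immersion* is a map of oriented 3-manifolds which is an orientation-preserving local diffeomorphism off a link $R$ in the source, and has the local form $(z,t)\mapsto(z^2,t)$ along $R$. Call $R$ its *ramification*. The modifications below replace tame balls by tame balls. Each time, the new source is smoothed so that the map has the stated form; in dimension 3 this does not change the diffeomorphism type.

The next result is a relative analogue of a theorem of Hilden, Montesinos and Thickstun [16].

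**PROPOSITION 2.3.** *Every orientation-preserving immersion of a ball $D\subset S^3$ into $S^3$ extends to a branched immersion $f\colon S^3\to S^3$ whose ramification is an unknot, disjoint from $D$ and embedded by $f$.*

*Proof.* (A) *Making the ramification an unlink.* Since $\pi_2S^3=\pi_2SO(3)=0$, the differential of the immersion extends to a fibrewise isomorphism $TS^3\to TS^3$. By the wrinkling theorem of Eliashberg and Mishachev [11], the immersion therefore extends to a map which is an immersion off finitely many disjoint balls in $S^3\setminus D$. Near each ball, in suitable charts of source and target, it is the germ along the unit ball of
$$(y,z)\mapsto\big(y,\ z^3+3(|y|^2-1)z\big),\qquad y\in\mathbf R^2,\ z\in\mathbf R .$$

This map carries the unit ball homeomorphically, reversing orientation, onto a lens $\Lambda$. Replace the ball by the closure of $S^3\setminus\Lambda$, mapped by inclusion. At a fold point, the exterior covers the side of $\partial\Lambda$ lying in $\Lambda$, and the new ball covers the other side. Around the equator the two together wind twice. So the new map is a branched immersion, ramified along the equators, and these bound disjoint disks in $S^3\setminus D$.

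(B) *Bubbling.* Suppose a disk misses the ramification and is embedded by the map. Cut the source along the disk, cut a new copy of $S^3$ along its image, and glue crosswise. The source is unchanged topologically, and the boundary of the disk becomes a new ramification circle. In particular we may suppose the ramification nonempty.

(C) *Joining two components.* Let $\alpha$ be an arc in $S^3\setminus D$ joining components $R_1$ and $R_2$, with interior missing all the spanning disks. By general position its image is embedded. Choose small balls $B_1,B_2$ about its ends, doubly covering balls $b_1,b_2$. Bubble along a thin ribbon which follows $\alpha$ and stops inside $B_1$ and $B_2$, short of the ramification.

Over $b_i$, the ball $B_i$ has now become a connected 3-fold cover, branched over two trivial arcs whose monodromies are distinct transpositions. This is the cover $(z,s)\mapsto(z^3-3z,s)$ of a large disk times $[0,1]$. The remaining piece of $\alpha$ is the segment from $z=-1$ to $z=1$. Perform Montesinos' move [23], replacing this cover by
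$$(z,s)\mapsto(z^3-3e^{2\pi is}z,\ s).$$
The covering of the boundary is unchanged, and the source is still a ball. The ramification changes from $z=\pm1$ to $z=\pm e^{\pi is}$, which is a band sum along that piece of $\alpha$.

After doing this at both ends, $R_1$, $R_2$ and the edge of the ribbon have become one circle. It bounds the union of three disks and two bands, which is a disk missing the other spanning disks. Repeat until one unknot $R$ remains.

Finally, on a small ball about a point of $R$, the map may be composed with any diffeomorphism supported inside the image of that ball. Such changes put $f|R$ in general position, making it an embedding. ∎

**COROLLARY 2.4.** *There is a framed knot type $(K,\lambda)$ with the following property. Let $N\subset S^3$ be a piecewise smooth solid torus of type $K$, with meridian $\mu$ and longitude $\lambda$. For each $k\ge1$ there are a solid torus $Q_k$ and an immersion $f\colon Q_k\to S^3$ such that:*

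1. *$f|\partial Q_k$ is the covering of $\partial N$ belonging to the subgroup $\langle2k\mu,\lambda\rangle$, and $f$ maps a collar of $\partial Q_k$ to the outside of $N$;*
2. *a lift of $\lambda$ bounds a disk in $Q_k$;*
3. *the interior of $Q_k$ contains $k$ disjoint copies of $D$, on all of which $f$ is the same immersion, and this immersion has a twin.*

*Proof.* Apply 2.3 to one of a pair of twins, and put $K=f(R)$. A thin tube about $R$ is a double branched cover of a tube about $K$. Let $\lambda$ be the image of the Seifert longitude of $R$. After composing with a diffeomorphism, we may suppose that $N$ lies concentrically inside the tube about $K$. Remove from $S^3$ the component of $f^{-1}(\operatorname{Int}N)$ containing $R$. Since $R$ is unknotted, what remains is a solid torus $Q_1$. Let $Q_k$ be its $k$-fold cover. ∎

## §3. Knotted corners; products with a circle

Put $d=n-1$.

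**LEMMA 3.1.** *For every $L>0$ there is a compact connected orientable hyperbolic $d$-manifold $W$ with corners, whose boundary consists of two totally geodesic hypersurfaces $F_0,F_1$ meeting at right angles along their common boundary $V$, such that:*

(a) *in the universal cover, any two distinct faces less than $L$ apart lie over different $F_i$, and they meet;*

(b) *some component $V_0$ of $V$ is nonzero in $H_{d-2}(W;\mathbf Q)$.*

*The manifolds $F_0$, $F_1$ and $V$ need not be connected.*

*Proof.* The form $x_1^2+\dots+x_d^2-\sqrt2x_0^2$ over $\mathbf Z[\sqrt2]$ defines a cocompact lattice in $\operatorname{Isom}\mathbf H^d$. It contains the reflections $s_0,s_1$ in $x_1=0$ and $x_2=0$. By residual finiteness it has an orientation-preserving normal subgroup $\Gamma$ of finite index whose nontrivial elements move every point more than $4L$.

Give the color $i$ to the $\Gamma$-translates of the mirror of $s_i$. Let $r,r'$ be the reflections in two of these hyperplanes less than $L$ apart. If their colors agree, then $rr'\in\Gamma$ moves some point less than $2L$, so $r=r'$. Otherwise $r\ne r'$, while $(rr')^2\in\Gamma$ moves some point less than $4L$. In that case the hyperplanes meet orthogonally.

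By the virtual retraction theorem of Bergeron, Haglund and Wise [5], some subgroup $\Gamma'$ of finite index in $\Gamma$ retracts onto a subgroup of finite index in the stabilizer of $\{x_1=x_2=0\}$. Hence a closed orientable quotient of this subspace represents a nonzero rational homology class of $\mathbf H^d/\Gamma'$.

Cut $\mathbf H^d/\Gamma'$ along the images of the colored hyperplanes. Let $W$ be a piece with a corner $V_0$ coming from $\{x_1=x_2=0\}$. ∎

**CONSTRUCTION 3.2.** Every knot has an arc presentation [9]. Equivalently, it is represented by a geodesic polygon in $S^3\subset\mathbf C^2$ whose vertices lie alternately on the two coordinate circles. Represent $K$ in this way, with vertices $x_j$, $j\in\mathbf Z/\ell$, where $\ell>4$ is even. Consecutive vertices are orthogonal.

Take copies $W_j$ of $W$, $j\in\mathbf Z/\ell$. Glue $W_j$ to $W_{j+1}$ by the identity along a copy $F_j$ of $F_{j\bmod2}$. The result is a closed orientable manifold $X$ containing $V$, with cone angle $\ell\pi/2>2\pi$ along $V$. Its metric can therefore be smoothed to one of negative curvature [15]. Since $X$ folds onto $W$,
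$$[V_0]\ne0\quad\text{in }H_{d-2}(X;\mathbf Q).$$

**PROPOSITION 3.3.** *If $L$ is large, then $X\times S^1$ has a flat conformal structure with trivial holonomy along $S^1$, in which a tubular neighborhood of $V\times S^1$ is the Riemannian product $V\times Q_1$. Here $Q_1$ has the spherical metric induced by $f$.*

*Proof.* Let $C_j\subset S^3$ be the great circle orthogonal to $x_{j-1}$ and $x_j$. Let $S_j$ be the great 2-sphere orthogonal to $x_j$. The products $W_j\times C_j$, $F_j\times S_j$ and $V\times S^3$ are conformally flat, each being a hyperbolic manifold times a unit sphere.

Let $z\in W_j$ be at distance $s$ from $F_j$, with foot $y$. Let $y$ be at distance $t$ from $V$, with foot $v$. In the corresponding collars define
$$W_j\times C_j\to F_j\times S_j,\qquad(z,c)\mapsto(y,\ x_{j-1}\tanh s+c\operatorname{sech}s),\tag2$$
$$F_j\times S_j\to V\times S^3,\qquad(y,u)\mapsto(v,\ x_j\tanh t+u\operatorname{sech}t).\tag3$$
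For $W_{j+1}\times C_{j+1}$, use (2) with $x_{j+1}$ in place of $x_{j-1}$.

The map (2) is conformal, because
$$\cosh^2\!s\;g_{F}+ds^2+dc^2=\cosh^2\!s\,(g_F+g_{S^2}).$$
The same calculation applies to (3). Their composite is
$$(z,c)\mapsto\Big(v,\ \frac{\alpha x_{j-1}+\beta x_j+c}{\sqrt{1+\alpha^2+\beta^2}}\Big),\tag4$$
where $\alpha$ and $\beta$ are the hyperbolic sines of the distances from $z$ to $F_j$ and $F_{j-1}$. By symmetry, passing through $F_{j-1}$ gives the same map.

For a large number $w$, define:

- $\Sigma_j\subset S^3$, the closure of the set of second coordinates in (4) with $\alpha,\beta\ge\sinh w$. It is a thin spindle about the edge $x_{j-1}x_j$.
- $b_j=\{x:\langle x,x_j\rangle\ge\tanh(w+1)\}$, a small ball about $x_j$.
- $A_j$, the annulus obtained from $S_j$ by deleting the two caps $\langle u,x_{j\pm1}\rangle>\tanh w$.

The two spindles at $x_j$ meet $b_j$ in the cones on those caps. Fix $w$ so large that $N=\bigcup(\Sigma_j\cup b_j)$ is a solid torus with core $K$. Then take $L\ge100w$. By 3.1(a), all the collars used below are embedded and overlap only as in (2)–(4).

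Let $W_j^\circ$ be the set of points of $W_j$ at distance at least $w$ from its boundary. Let $F_j^\circ$ be the set of points of $F_j$ at distance at least $w+1$ from $V$. Glue the pieces $W_j^\circ\times C_j$ and $F_j^\circ\times A_j$ along $F_j^\circ\times\partial A_j$, using (2). The result is a compact conformally flat manifold $O$. By (3) and (4), a neighborhood of $\partial O$ is conformally identified with a neighborhood of $V\times\partial N$ in $V\times N$.

Identify each $C_j$ with $S^1$, oriented as a meridian of $N$, and extend to identifications $A_j\cong[-w,w]\times S^1$. This gives $O\cong X^\circ\times S^1$, where
$$X^\circ=\bigcup W_j^\circ\ \cup\ \bigcup F_j^\circ\times[-w,w]$$
is the exterior of a tubular neighborhood $V\times D^2$ of $V$ in $X$. On the boundary, this is the identity of $V$ times an identification $\partial N\cong\partial D^2\times S^1$. After inserting Dehn twists in one $A_j$, we may suppose that $\partial D^2$ is the longitude $\lambda$.

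Now pass to the double cover of $O$ in the $S^1$ direction. By 2.4(1), its boundary is $V\times\partial Q_1$, and gluing on $V\times Q_1$ extends the flat conformal structure. By 2.4(2), the product structure of $\partial Q_1$ extends to $Q_1\cong D^2\times S^1$. The closed manifold is therefore $X\times S^1$. The circle factor has trivial holonomy because $\mathbf H^d\times C_j$ embeds conformally in $S^n$. ∎

**THEOREM 3.4.** *There is a sequence of flat conformal structures on $M=X\times S^1$, all with the same holonomy, which meets infinitely many components of $\mathcal M(M)$.*

*Proof.* Fix a product metric $g_0$ on $M$, and let $\pi_*$ denote integration over $S^1$. The form $p(g_0)$ is pulled back from $X$, so $\pi_*p(g_0)=0$. For conformally flat $g$ we may therefore define
$$c(g)=[\pi_*T(g_0,g)]\in H^2(X;\mathbf R).$$
Since $c(g')-c(g)=\pi_*\operatorname{cs}(g,g')$, the function $c$ is locally constant by 1.1. In particular it is constant on conformal classes.

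(A) *The function $c$ takes infinitely many values.* Represent the structure of 3.3 by a metric $g$ equal to the product metric near $V_0\times D$. Let $g'$ be obtained by replacing $f|D$ with its twin, on $V_0\times D$ only. Then $g'$ is conformally flat, and its holonomy along $S^1$ is still trivial.

The form $T(g,g')$ is supported in $V_0\times D$, where it is pulled back from a compactly supported 3-form on $\operatorname{Int}D$ of integral $\pm4$. Thus $c(g')-c(g)$ is $\pm4$ times the Poincaré dual of $[V_0]$, which is nonzero. Exchanging $g$ and $g'$ if necessary, suppose $c(g)\ne0$.

Let $g_k$ be the pullback of $g$ by $(x,\theta)\mapsto(x,k\theta)$, for $k\geq 1$. All the $g_k$ have the same holonomy. These coverings preserve the connection of $g_0$, so
$$c(g_k)=k\,c(g).$$

(B) *A subgroup of finite index in $\operatorname{Diff}M$ preserves $c$.* For $n=3$, equation (1) shows that the orientation-preserving diffeomorphisms do so. Let $n\ge4$.

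First let $\varphi$ be homotopic to the identity. Its mapping torus $M_\varphi$ is homotopy equivalent to $M\times S^1$, which is nonpositively curved. By Mishchenko's theorem [21], a homotopy equivalence to a closed nonpositively curved manifold preserves rational Pontryagin classes. So $p_1(M_\varphi)$ vanishes on $z\times S^1$ for every 3-cycle $z$ of $M$.

For a conformally flat metric $h$, compute this number with the connection interpolating between those of $h$ and $\varphi^*h$. The cycle consists of $z\times[0,1]$ and a 4-chain in a fibre, where $p(h)=0$. The number is therefore $\pm\langle\operatorname{cs}(h,\varphi^*h),z\rangle$. It follows that $\varphi$ preserves $c$.

Next let $\varphi_u(x,\theta)=(x,\theta+u(x))$, where $u\colon X\to S^1$. The connections of $g_0$ and $\varphi_u^*g_0$ both make $\partial_\theta$ parallel, and they induce the same connection on $TM/\mathbf R\partial_\theta$. Hence $T(g_0,\varphi_u^*g_0)=0$. Since $\pi_*\varphi_u^*=\pi_*$, the map $\varphi_u$ also preserves $c$.

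Finally, the fundamental group of a closed negatively curved manifold of dimension at least 3 has trivial center and finite outer automorphism group ([13, 5.4.A]; [6]). So a subgroup of finite index in $\operatorname{Diff}M$ acts trivially on the center $\mathbf Z$ of $\pi_1M$, and by inner automorphisms on $\pi_1X$. As $M$ is aspherical, each element of that subgroup is homotopic to some $\varphi_u$. This proves (B).

By (B), the set $\{c(\varphi^*h):\varphi\in\operatorname{Diff}M\}$ is finite for each conformally flat $h$, and it defines a locally constant function on $\mathcal M(M)$. By (A), this function takes infinitely many values on the $g_k$. ∎

**COROLLARY 3.5.** *For $n=4$, the moduli space of self-dual conformal structures on $X\times S^1$ has infinitely many components.*

*Proof.* The signature is zero, so the two halves of the Weyl tensor of any metric have equal $L^2$ norms. The self-dual metrics are therefore exactly the conformally flat ones. ∎

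## §4. A hyperbolic example

A closed hyperbolic manifold has no nontrivial self-coverings. Their role will be taken by wedges of increasing angle, inserted along a totally geodesic surface.

**CONSTRUCTION 4.1.** By Andreev's theorem [1], there is a hyperbolic dodecahedron of finite volume with angle $\pi/3$ along the three edges at one vertex, and right angles along all other edges. That vertex is its only ideal vertex. Color the three faces meeting there 1, 2, 3.

Glue $2^9$ copies, indexed by $(\mathbf Z/2)^9$, by reflection in the other nine faces. This gives a connected orientable hyperbolic manifold $Y$ with corners. Its faces are colored, its edges separate different colors and have angle $\pi/3$, and each cusp has an equilateral triangle as cross-section.

Tile the plane by unit equilateral triangles, and color the edges by folding the plane onto one triangle. A row of triangles is the strip $0\le y\le\sqrt3/2$. For an integer $m\geq1$, let $A$ be its quotient by the color-preserving translation $x\mapsto x+12m$.

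Take one copy of $Y$ for each triangle of $A$. Whenever two triangles share an edge, glue the corresponding copies along the faces of that color. The result $C$ has totally geodesic boundary $\partial_0C\sqcup\partial_1C$, corresponding to $y=0$ and $y=\sqrt3/2$. In upper half-space coordinates $(x,y,t)$, each of its cusps is $A\times[t_0,\infty)$, with $t_0$ independent of $m$.

The double of $C$ is a complete orientable hyperbolic 3-manifold of finite volume. Let $M$ be obtained from it by Dehn filling every cusp along the $x$-direction. These slopes have length $12m/t_0$. The Gromov–Thurston $2\pi$ theorem [7] says that filling along slopes longer than $2\pi$ yields a negatively curved manifold. So for large $m$, geometrization [24] shows that $M$ is hyperbolic.

**CONSTRUCTION 4.2.** For $k\ge1$, put a flat conformal structure on the double by inserting the wedges
$$\partial_0C\times[0,(4k-1)\pi]\qquad\text{and}\qquad\partial_1C\times[0,\pi]$$
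between the two copies of $C$. The first copy develops into the upper half-space, and the second into its mirror image. Each wedge develops by rotating a boundary plane about its circle at infinity. The holonomy factors through the folding map onto $C$.

Fix $\rho>t_0+1$. In each end, the points developing outside the cylinder $y^2+t^2=\rho^2$ form a $2k$-fold cyclic cover of its exterior, modulo the translation by $12m$. Delete these points. Call the remaining compact manifold $O_k$.

Next bend $O_k$, in the manner of Johnson and Millson [17]. In each period of length 12 of $A$, choose two interior edges of different directions, near $x=3$ and $x=9$, and call them *hinges*. A hinge $e$ determines a two-sided totally geodesic surface $S_e\subset C$.

Choose disjoint neighborhoods $U_e$ which deformation retract to the $S_e$ and meet each cusp in a slab bounded by two planes $x=\text{const}$. Choose smooth functions $\beta_e\colon U_e\to[0,1]$ passing from 0 on the left to 1 on the right. Require them to depend only on $x$ in the cusps, and to be constant along the normals near $\partial C$. Make these choices periodically and independently of $m$, and pull them back to $O_k$.

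Let $\delta$ be a developing map of a component of the preimage of $U_e$. Let $R_\theta$ be rotation about the circle at infinity of the corresponding lift of $S_e$, directed so as to push the first copy of $S_e$ to the right. It commutes with the holonomy of this component. Given an angle $\theta_e$, replace $\delta$ by
$$q\mapsto R_{\theta_e\beta_e(q)}\,\delta(q).$$

This is a local diffeomorphism provided $1+\theta_e\,d\beta_e(Z)>0$, where $Z$ is the pullback of the generator of the rotation. The function $d\beta_e(Z)$ is $2\pi$-periodic across the wedges, so it is bounded independently of $k$ and $m$. Hence there is $\theta_0>0$, independent of $k$ and $m$, such that any angles with $|\theta_e|\le\theta_0$ define a flat conformal structure on $O_k$.

Near each boundary torus, the new developing map is the old one followed by
$$\Phi(x,y,t)=G(x)\,(0,y,t).$$
Here $G(x)$ is the Euclidean motion composed of the translation by $x$ and the rotations about the hinges passed so far. The map $\Phi$ is the same for all cusps and all $k$.

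**LEMMA 4.3.** *For large $m$, the angles can be chosen with $|\theta_e|\le\theta_0$ so that $\Phi$ has period $12m$ and embeds the solid cylinder of radius $\rho$, modulo this period, as a solid torus $N$ of type $K$. Moreover, the lines parallel to the axis can be made to go to longitudes $\lambda$.*

*Proof.* Represent $K$ by a curve of length 1 with nowhere vanishing curvature and with Frenet framing $\lambda$. This is possible because small curls change that framing by $\pm1$. After a small perturbation, the infinitesimal rotations about its tangent lines span the Lie algebra of Euclidean motions.

Take the tangent as $x$-axis and the principal normal as $t$-axis. The Frenet frame does not rotate about the principal normal. It is therefore a closed solution of
$$\mathcal G^{-1}\mathcal G'=\partial_x+u_1(s)J_1+u_2(s)J_2,\qquad\mathcal G(0)=1,\quad0\le s\le1,$$
where $J_1,J_2$ generate rotation about the lines through the origin parallel to the two kinds of hinge.

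Rotation about the $x$-axis is a linear combination of $J_1$ and $J_2$. Varying $(u_1,u_2)$ in that direction near $s$ varies $\mathcal G(1)$ by a rotation about the tangent line at $s$. So there is a family $(u_1^v,u_2^v)$, for $v$ near $0\in\mathbf R^6$, such that $v\mapsto\mathcal G^v(1)$ is a local diffeomorphism.

Give the two hinges of the $j$th period the angles $u_1^v(j/m)/m$ and $u_2^v(j/m)/m$. After shrinking space by the factor $12m$, the frames $G(12ms)$ are Euler approximations to $\mathcal G^v(s)$, and converge to them uniformly in $s$ and $v$. By degree theory, for large $m$ there are $v_m\to0$ for which $G(12m)=1$ exactly. Then $\Phi$ is periodic.

The angles are $O(1/m)$. The shrunken cores converge in $C^1$, together with their frames, to the chosen framed curve, while the radius of the tube tends to zero. So for large $m$ the tube is embedded and has the required type and framing. ∎

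**THEOREM 4.4.** *For large $m$, the $\eta$-invariant is unbounded on the conformally flat metrics of the closed hyperbolic manifold $M$. In particular, $\mathcal M(M)$ has infinitely many components.*

*Proof.* Fix $m$ and the angles as in 4.1 and 4.3. Each boundary torus of $O_k$ develops as the covering of $\partial N$ belonging to $\langle2k\mu,\lambda\rangle$, with its collar inside $N$. By 2.4(1), attaching a copy of $Q_k$ to each torus gives a closed conformally flat manifold. By 2.4(2) and 4.3, the filling slopes are the $x$-directions. So this manifold is $M$, whatever $k$ may be.

Consider the $k$ copies of $D$ in one of the solid tori. Choose a metric in the conformal class which is spherical on them, and replace $f$ by its twin on $i$ of them. By (1) and 2.1, this changes $\eta$ by $\pm4i/3$, with a sign independent of $i$.

Thus for every $k$, the values of $\eta$ on conformally flat metrics of $M$ include an arithmetic progression of $k+1$ terms with difference $4/3$. They are therefore unbounded, and 1.2 gives the last assertion. ∎

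*Remark 4.5.* The construction depends on immersed, rather than embedded, balls. It does not decide whether the Kleinian structures on a fixed closed manifold can meet infinitely many components.
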